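\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\fh{\mathfrak{h}}
\newcommand\bp{\mathbf{p}}
\newcommand\bx{\mathbf{x}}
\newcommand\ve{\varepsilon}
\newcommand\RE{\mathrm{Re}\,}
\newcommand\IM{\mathrm{Im}\,}
\newcommand\Ker{\mathrm{Ker}\,}
\newcommand\inpr[2]{\langle{#1,#2}\rangle}

\begin{document}
\title{Almost all local algebras are type III$_1$ factors}
\author{Claude}
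\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the type of the von Neumann algebras of double cones in quantum field theory using only the
general axioms, with no assumption on scaling limits or on the modular groups of wedges.
For almost every radius, the vacuum state has trivial centralizer on the algebra of a double cone, and so
this algebra, unless it is $\C$, is a type III$_1$ factor.
The proof resembles the method of sum systems and addits from the theory of $E_0$-semigroups, and it covers
thermal states as well.
The exceptional radii form a null set even for the Hausdorff measure with gauge $t\log(1/t)$.
Finally, we construct Poincar\'e covariant nets showing that exceptions do occur: type I factors may appear
at any countable set of radii greater than $1$, and, for any $b>1$, non-trivial centers may appear on a set
of positive measure for the gauge $t\log^b(1/t)$.
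\end{abstract}

\maketitle

\section{Introduction}
A local net assigns to each double cone $O$ in Minkowski space the von Neumann algebra $\cA(O)$ of the
observables measurable in $O$.
These algebras have long been expected to be type III$_1$ factors.
The problem of deriving their type from the general axioms, namely isotony, locality, covariance, positivity
of the energy and uniqueness of the vacuum, goes back to Kadison \cite{Ka}.
We refer to \cite{Ha} and \cite{Y} for surveys.

The axioms alone have so far given rather little.
Kadison showed that the local algebras are not finite.
Borchers showed that a non-zero local projection becomes equivalent to the identity in the algebra of a slightly
larger region (\cite{Bo}).
Araki proved that the local algebras of the free field are type III factors (\cite{Ara1}, \cite{Ara2}).
Driessler and Longo settled the case of wedges, and of dilation invariant theories (\cite{Dr}, \cite{Lo}).
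Their arguments need a non-compact semigroup of symmetries mapping the region into itself, and a double cone in a
massive theory has none.

To our knowledge, the best general result for double cones is that of Fredenhagen \cite{F}, put in an
intrinsic form by Buchholz and Verch \cite{BV}.
It gives type III$_1$ under two additional hypotheses: the modular groups of wedges are the Lorentz
boosts, and the theory has a non-trivial scaling limit.
The second hypothesis does not follow from the axioms (\cite{Lu}), and the conclusion says nothing about the center.
Under a phase space condition in addition, Buchholz, D'Antoni and Fredenhagen \cite{BDF} showed that $\cA(O)$ is the tensor
product of the injective type III$_1$ factor with its center, which again remained undetermined.

Our method has a parallel in another subject.
To decide the type of a generalized CCR flow, Izumi and Srinivasan \cite{IS} work with its sum system, a family
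$\{G_{s,t}\}$ of real Hilbert spaces indexed by intervals, and with addits, which are vectors depending additively on
the interval.
Real and imaginary addits have a non-degenerate pairing, which vanishes for disjoint intervals
(\cite[Proposition 4.3, Lemma 4.4]{IS}).
Cutting an interval into many short pieces leaves the pairing unchanged but probes the norm at small scales, and
a mismatch between the two forces type III (\cite[Theorems 4.9 and 6.4]{IS}).
The type of their local algebras is also decided by an integral test at short distances
(\cite[Theorem 8.5]{IS}).

In this paper we present a similar argument, in their language but without a Gaussian model.
Concentric double cones of any net give a family of real Hilbert spaces $G_{r,s}$.
The part of the imaginary addit is played by the time derivative of a real one.
The pairing is then local because signals travel with finite speed, and non-degenerate because the energy is positive.
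If the vacuum had a non-trivial centralizer for too many radii, we could integrate elements of these centralizers
to an addit whose norm on short intervals is too small to support the pairing.
This step is a sum rule, related to the classical fact that a quantum field has no value at a point (\cite{W}).
The passage from a trivial centralizer to type III$_1$ is the one used by Longo \cite{Lo}.

We conclude that, in every local net and for almost every radius, the algebra of a double cone is either $\C$ or
a type III$_1$ factor (Theorem \ref{main}).
Neither Lorentz covariance nor additivity is needed.
For split nets we obtain the injective type III$_1$ factor itself.
The underlying criterion (Theorem \ref{criterion}) applies also to other regions and to thermal states.

Finally, we show that the words ``almost every'' cannot be deleted.
There are Poincar\'e covariant nets with type I local algebras (Theorem \ref{typeI}).
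There are also Poincar\'e covariant nets with the Reeh--Schlieder property whose algebras have a center for a Cantor set
of radii, and these show that our bound on the exceptional set has the right power of the logarithm
(Theorem \ref{center}).
We do not know whether exceptional radii can occur for additive nets.
In particular our theorem does not contain Fredenhagen's, which holds for every radius under its stronger hypotheses.

We close the introduction with the definitions.
All Hilbert spaces are separable.
Let $V_+=\{(t,\bx)\in\R^{1+n};\;t>|\bx|\}$, where $n\geq1$.
For a timelike unit vector $u\in V_+$ and $r>0$, we set
$$O^u_r=(-ru+V_+)\cap(ru-V_+).$$
The translates of these sets are the double cones of radius $r$.
For $u_0=(1,0)$ we write $O_r=O^{u_0}_r$.

\begin{definition}
A local net consists of von Neumann algebras $\cA(O)$ on a Hilbert space $H$, indexed by the double cones, a continuous
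unitary representation $U$ of $\R^{1+n}$ on $H$, and a unit vector $\Omega$, satisfying the following.
\begin{itemize}
\item[(i)] $\cA(O)\subset\cA(\tilde O)$ if $O\subset\tilde O$. The two algebras commute if $O$ and $\tilde O$ are
spacelike separated.
\item[(ii)] $U(w)\cA(O)U(w)^*=\cA(O+w)$ for all $w\in\R^{1+n}$.
\item[(iii)] The spectrum of $U$ is contained in $\overline{V_+}$.
\item[(iv)] The space of $U$-invariant vectors is $\C\Omega$, and $\Omega$ is cyclic for $\bigcup_O\cA(O)$.
\end{itemize}
\end{definition}

The net is Poincar\'e covariant if $U$ extends to a representation of the proper orthochronous Poincar\'e group which
fixes $\Omega$ and satisfies the analogue of (ii).
It has the Reeh--Schlieder property if $\Omega$ is cyclic for every $\cA(O)$.
It is split if there is a type I factor between $\cA(O)$ and $\cA(\tilde O)$ whenever $\overline{O}\subset\tilde O$.

\section{Preliminaries and notation}

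Here we collect the standard facts that we need.
Inner products are linear in the first variable.
For a closed real subspace $K$ of $H$, we set
$$K'=\{\eta\in H;\;\IM\inpr{\xi}{\eta}=0\ \mbox{for all}\ \xi\in K\}.$$
This is the orthogonal complement of $iK$ for the real inner product $\RE\inpr{\cdot}{\cdot}$.

Let $M$ be a von Neumann algebra with a separating unit vector $\Omega$, and let $\omega$ be the vector state.
We denote by $K(M)$ the closure of $\{x\Omega;\;x=x^*\in M\}$, and by
$$C(M)=\{x\in M;\;\omega(xy)=\omega(yx)\ \mbox{for all}\ y\in M\}$$
the centralizer, which is also the fixed point algebra of the modular group $\sigma^\omega$.
For self-adjoint $x$ and $y$ we have $\omega(xy-yx)=2i\,\IM\inpr{y\Omega}{x\Omega}$, and hence
\begin{equation}\label{cent}
x\Omega\in K(M)\cap K(M)',\quad \forall~x=x^*\in C(M).
\end{equation}

The first lemma is taken from \cite{Lo}, and we recall its proof.

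\begin{lemma}\label{ergodic}
If $C(M)=\C$, then $M$ is either $\C$ or a type III$_1$ factor.
\end{lemma}

\begin{proof}
The center lies in $C(M)$, so $M$ is a factor.
Since $C(M)$ is a factor, the spectrum of the modular operator equals Connes' invariant $S(M)$, whose non-zero part is a
closed subgroup of the multiplicative group $(0,\infty)$ (\cite[Section 3.2]{Co}).
If $M$ is not of type III$_1$, then $\sigma^\omega$ is therefore periodic, and $M$ is spanned by elements $x\neq0$ with
$\sigma^\omega_t(x)=\lambda^{it}x$.
For such $x$, both $x^*x$ and $xx^*$ are in $C(M)$, and so both are equal to $\|x\|^2$.
The KMS condition gives $\lambda=1$. Thus $x\in\C$.
\end{proof}

\begin{lemma}\label{equal}
If $N\subset M$ is a von Neumann subalgebra with $K(N)=K(M)$, then $N=M$.
\end{lemma}

\begin{proof}
Restricting to $\overline{M\Omega}=\overline{N\Omega}$, we may assume that $\Omega$ is cyclic for both algebras.
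The Tomita operator is determined by the real subspace, so $N$ and $M$ have the same modular conjugation $j$.
Hence $N'=jNj\subset jMj=M'$.
\end{proof}

\begin{lemma}\label{separating}
In a local net, $\Omega$ is separating for every $\cA(O)$.
\end{lemma}

\begin{proof}
Let $x\in\cA(O)$ with $x\Omega=0$, and let $y\in\cA(\tilde O)$.
For $w$ in a non-empty open set, $\tilde O+w$ is spacelike to $O$, and then
$xU(w)y\Omega=U(w)yU(w)^*x\Omega=0$.
By the spectrum condition, $w\mapsto xU(w)y\Omega$ is the boundary value of a function holomorphic in a tube.
So it vanishes identically, by the edge of the wedge theorem.
Thus $xy\Omega=0$ for every local $y$, and $x=0$.
\end{proof}

A gauge is a continuous non-decreasing function $h$ on $[0,\infty)$ which vanishes exactly at $0$.
We denote the corresponding Hausdorff measure on $\R$ by $\mathcal{H}^h$, and Lebesgue measure by $|\cdot|$.
For $b>0$, let $h_b$ be a gauge equal to $t\log^b(1/t)$ for small $t$.

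\begin{definition}
A Borel set $X\subset\R$ is thin if $\mathcal{H}^h(X)=0$ for every gauge $h$ satisfying
\begin{equation}\label{test}
\int_0^1\frac{dt}{h(t)}=\infty.
\end{equation}
\end{definition}

Thus a thin set has Lebesgue measure zero, and even $\mathcal{H}^{h_1}$-measure zero.
We use Frostman's lemma in the following form (see \cite[Section II]{Ca}); for $h(t)=t$ it is trivial.

\begin{theorem}\label{frostman}
Let $X\subset\R$ be a Borel set with $\mathcal{H}^h(X)>0$.
Then there is a non-zero finite measure $\nu$, supported by a compact subset of $X$, such that
$\nu(I)\leq h(|I|)$ for every bounded interval $I$.
\end{theorem}

\section{Causal chains and addits}

In this section we isolate the structure on which the proof depends.
Locality is not part of it.

\begin{definition}\label{chain}
Let $J\subset\R$ be an open interval.
A causal chain consists of von Neumann algebras $\{M_r\}_{r\in J}$ on $H$, a unitary group $U_t=e^{itP}$ with $P$
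self-adjoint, and a unit vector $\Omega\in\Ker P$, satisfying the following.
\begin{itemize}
\item[(i)] $U_tM_rU_t^*\subset M_s$ whenever $|t|\leq s-r$.
\item[(ii)] $\Omega$ is separating for every $M_r$.
\item[(iii)] Either $P\geq0$, or the vector state of $\Omega$ is a KMS state for $\mathrm{Ad}\,U_t$, at an inverse
temperature $0<\beta<\infty$, on an invariant von Neumann algebra containing every $M_r$.
\end{itemize}
\end{definition}

In the case $P\geq0$ we put $\beta=\infty$.
Fix a causal chain. We set $K_r=K(M_r)$, and let $\cK$ be the closure of the increasing union $\bigcup_rK_r$.
By (i),
\begin{equation}\label{speed}
U_tK_r\subset K_s,\quad |t|\leq s-r.
\end{equation}
Our substitute for a sum system is the family
$$G_{r,s}=K_s\cap K_r',\quad r\leq s,$$
which increases with the interval $[r,s]$.
We allow $r=s$. According to (\ref{cent}), the space $G_{r,r}$ contains the vectors coming from the centralizer of $M_r$.

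\begin{definition}
Let $r_0<r_1$ be points of $J$.
An addit on $(r_0,r_1]$ is a family of vectors $\{x_I\}$, indexed by the intervals $I=(r,s]\subset(r_0,r_1]$, such that
$$x_{(r,s]}\in G_{r,s},\qquad x_{(r,s]}+x_{(s,s']}=x_{(r,s']}.$$
\end{definition}

We would like to pair $x_I$ with the time derivative $iPx_{I'}$ by means of the symplectic form.
As this derivative need not exist, we regularize.
For $\ve>0$ and $\xi,\eta\in\cK$, we set
\begin{equation}\label{pairing}
B_\ve(\xi,\eta)=\frac12\int_0^\ve\IM\inpr{(U_t-U_{-t})\xi}{\e\eta}\,dt=\RE\inpr{F_\ve(P)\xi}{\eta},
\end{equation}
where $F_\ve(\lambda)=(1-\cos\ve\lambda)/\lambda$ and $F_\ve(0)=0$.
This is a bounded symmetric real bilinear form, norm continuous in $\ve$.

\begin{lemma}\label{positive}
Let $\xi\in\cK$. Then
\begin{itemize}
\item[(1)] $B_\ve(\xi,\xi)\geq0$.
\item[(2)] $\int_0^\infty\ve^{-2}B_\ve(\xi,\xi)\,d\ve\leq\frac{\pi}{2}\|\xi\|^2$.
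\item[(3)] If $\xi\notin\Ker P$, then $\liminf_{\ve\to+0}\ve^{-2}B_\ve(\xi,\xi)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu_\xi$ be the spectral measure of $P$ in the vector $\xi$.
For every Borel set $S\subset(0,\infty)$ we have
\begin{equation}\label{balance}
\mu_\xi(-S)=\int_Se^{-\beta\lambda}\,d\mu_\xi(\lambda).
\end{equation}
Indeed, for $\beta=\infty$ both sides vanish.
For $\beta<\infty$ and $\xi=x\Omega$ with $x=x^*\in M_r$, this is the spectral form of the KMS condition
(\cite[Proposition 5.3.14]{BR}), and it passes to norm limits.
Since $F_\ve$ is odd, we get
$$B_\ve(\xi,\xi)=\int_{(0,\infty)}\frac{1-\cos\ve\lambda}{\lambda}\,(1-e^{-\beta\lambda})\,d\mu_\xi(\lambda).$$
This proves (1).
Statement (2) follows from $\int_0^\infty\ve^{-2}F_\ve(\lambda)\,d\ve=\pi/2$ for $\lambda>0$.
By Fatou's lemma, the lower limit in (3) is at least
$\frac12\int_{(0,\infty)}\lambda(1-e^{-\beta\lambda})\,d\mu_\xi(\lambda)$.
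If this number is zero, then $\mu_\xi((0,\infty))=0$, and (\ref{balance}) shows that $\mu_\xi$ is concentrated at $0$.
\end{proof}

The next proposition is the counterpart of \cite[Proposition 4.3]{IS}.

\begin{prop}\label{local}
Let $\{x_I\}$ be an addit. Then
\begin{itemize}
\item[(1)] $B_\ve(x_I,x_{I'})=0$ if the distance between $I$ and $I'$ is at least $\ve$.
\item[(2)] If $I$ is cut into consecutive half-open intervals $I_1,\dots,I_N$, all of length $\ve$ except for a possibly shorter
last one, then
$$B_\ve(x_I,x_I)\leq3\sum_{j=1}^NB_\ve(x_{I_j},x_{I_j}).$$
\end{itemize}
\end{prop}

\begin{proof}
(1) By symmetry we may assume $I=(r,s]$ and $I'=(r',s']$ with $r'-s\geq\ve$.
For $|t|\leq\ve$, (\ref{speed}) gives $U_tx_I\in K_{r'}$, while $x_{I'}\in K_{r'}'$.
So the integrand in (\ref{pairing}) vanishes.

(2) We expand $x_I=\sum_jx_{I_j}$.
By (1), only the terms $B_\ve(x_{I_j},x_{I_k})$ with $|j-k|\leq1$ survive.
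By Lemma \ref{positive},(1), each of them is at most
$\frac12\big(B_\ve(x_{I_j},x_{I_j})+B_\ve(x_{I_k},x_{I_k})\big)$.
\end{proof}

\section{A type III$_1$ criterion}

We keep the causal chain of the previous section.
We now apply Proposition \ref{local} to addits obtained by integrating vectors in the spaces $G_{r,r}$.

\begin{lemma}\label{borel}
Let $R_r$ be the real orthogonal projection onto $G_{r,r}$.
Then $r\mapsto R_r\eta$ is a Borel map for every $\eta\in H$.
\end{lemma}

\begin{proof}
Let $Q_r$ and $Q'_r$ be the real orthogonal projections onto $K_r$ and $K_r'$.
Both families are monotone, hence weakly Borel, and hence strongly Borel as $H$ is separable.
The same is then true of $(Q_rQ'_r)^k$, and of the strong limit $R_r=\lim_k(Q_rQ'_r)^k$.
\end{proof}

\begin{prop}\label{stationary}
Let $h$ be a gauge satisfying (\ref{test}).
Let $\nu$ be a finite measure with compact support in $J$, such that $\nu(I)\leq h(|I|)$ for every bounded interval $I$.
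If $r\mapsto\xi_r\in G_{r,r}$ is a bounded Borel map, then $\xi_r\in\Ker P$ for $\nu$-almost every $r$.
\end{prop}

\begin{proof}
We choose $r_0,r_1\in J$ such that $(r_0,r_1]$ contains the support of $\nu$, and set
$$x_I=\int_I\xi_r\,d\nu(r).$$
Since $G_{r,r}\subset G_{s,s'}$ for $r\in(s,s']$, this is an addit on $(r_0,r_1]$.
Fix $I$, and cut it as in Proposition \ref{local},(2).
The Schwarz inequality for the positive form $B_\ve$ gives
$$B_\ve(x_{I_j},x_{I_j})\leq\nu(I_j)\int_{I_j}B_\ve(\xi_r,\xi_r)\,d\nu(r).$$
As $\nu(I_j)\leq h(\ve)$, we get
$$B_\ve(x_I,x_I)\leq3h(\ve)\int_IB_\ve(\xi_r,\xi_r)\,d\nu(r).$$
We divide by $\ve^2h(\ve)$ and integrate in $\ve$.
By Tonelli's theorem and Lemma \ref{positive},(2),
$$\int_0^1\frac{B_\ve(x_I,x_I)}{\ve^2}\,\frac{d\ve}{h(\ve)}\leq\frac{3\pi}{2}\int_I\|\xi_r\|^2\,d\nu(r)<\infty.$$
In view of (\ref{test}), the lower limit of $\ve^{-2}B_\ve(x_I,x_I)$ as $\ve\to+0$ must be zero.
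Therefore $x_I\in\Ker P$, by Lemma \ref{positive},(3).

Now let $\eta\perp\Ker P$.
We have shown that $\int_I\inpr{\xi_r}{\eta}\,d\nu(r)=0$ for every $I$, and so $\inpr{\xi_r}{\eta}=0$ for
$\nu$-almost every $r$.
It remains to let $\eta$ run over a countable dense subset of $(\Ker P)^\perp$.
\end{proof}

\begin{theorem}\label{criterion}
For every causal chain, the set
$$X=\{r\in J;\;G_{r,r}\not\subset\Ker P\}$$
is a thin Borel set. For $r\in J\setminus X$ the following statements hold.
\begin{itemize}
\item[(1)] Every element of $C(M_r)$ commutes with the group $\{U_t\}$.
\item[(2)] If $\Ker P=\C\Omega$, then $C(M_r)=\C$. In consequence, $M_r$ is either $\C$ or a type III$_1$ factor.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\{\eta_k\}$ be a dense sequence in $H$, and let
$$X_k=\{r\in J;\;R_r\eta_k\notin\Ker P\}.$$
These sets are Borel by Lemma \ref{borel}, and their union is $X$.
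Suppose that $\mathcal{H}^h(X_k)>0$ for a gauge satisfying (\ref{test}).
Theorem \ref{frostman} provides a non-zero measure $\nu$ carried by $X_k$ to which Proposition \ref{stationary} applies.
Taking $\xi_r=R_r\eta_k$ there, we get $\nu(X_k)=0$, a contradiction.
So every $X_k$ is thin, and so is $X$.

Let $r\notin X$ and $x=x^*\in C(M_r)$.
By (\ref{cent}) we have $x\Omega\in G_{r,r}\subset\Ker P$.
For small $|t|$, the operator $U_txU_t^*-x$ belongs to $M_{r+|t|}$ and annihilates $\Omega$, so it is zero.
This proves (1).
If $\Ker P=\C\Omega$, then $x\Omega\in\C\Omega$, and $x$ is a scalar as $\Omega$ is separating.
Now (2) follows from Lemma \ref{ergodic}.
\end{proof}

\begin{cor}\label{injective}
Assume that $\Ker P=\C\Omega$, and that there is a type I factor between $M_s$ and $M_r$ whenever $s<r$.
Then for $r$ outside a thin set, $M_r$ is either $\C$ or the injective type III$_1$ factor.
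\end{cor}

\begin{proof}
The real orthogonal complements of $\bigcup_{s<r}K_s$ in $K_r$ are mutually orthogonal for different $r$.
So they vanish outside a countable set.
For the remaining $r$, Lemma \ref{equal} shows that $M_r=\bigvee_{s<r}M_s$.
Then $M_r$ is generated by an increasing sequence of type I factors, and is injective.
There is only one injective type III$_1$ factor with separable predual (\cite{H}).
\end{proof}

\begin{remark}
Condition (iii) of Definition \ref{chain} cannot be dropped.
Consider the trace representation of the Clifford algebra of the real space $L^2(\R)$, and let $\{U_t\}$ be induced by the shift.
The algebras $M_r$ generated by $L^2(-r,r)$ satisfy (i) and (ii), and $\Ker P=\C\Omega$, but they are all of type II$_1$.
Here $\beta=0$, and the pairing $B_\ve$ vanishes identically.
\end{remark}

\section{Application to local nets}

We can now prove the main result.

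\begin{theorem}\label{main}
Let $\cA$ be a local net, and let $u\in V_+$ be a timelike unit vector.
Then there is a thin set $X_u\subset(0,\infty)$, in particular a set of Lebesgue measure zero, with the following properties.
\begin{itemize}
\item[(1)] If $r\notin X_u$ and $O$ is a translate of $O^u_r$, then the vacuum state has trivial centralizer on $\cA(O)$,
and $\cA(O)$ is either $\C$ or a type III$_1$ factor.
\item[(2)] If $\cA$ is split, then the factors of type III$_1$ in (1) are injective.
\item[(3)] If $\cA$ is Poincar\'e covariant, then $X_u$ does not depend on $u$, so that (1) and (2) hold for all double
cones whose radius lies outside one thin set.
\end{itemize}
The case $\cA(O)=\C$ does not occur if $\dim H>1$ and $\cA$ has the Reeh--Schlieder property.
\end{theorem}

\begin{proof}
We set $J=(0,\infty)$, $M_r=\cA(O^u_r)$ and $U_t=U(tu)$.
Since $O^u_r+tu\subset O^u_s$ for $|t|\leq s-r$, condition (i) of Definition \ref{chain} holds.
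Condition (ii) is Lemma \ref{separating}.
The Minkowski product $k\cdot u$ is strictly positive for $k\in\overline{V_+}\setminus\{0\}$.
Hence $P\geq0$, and $\Ker P$ is the space of translation invariant vectors, which is $\C\Omega$.

Theorem \ref{criterion} gives (1) for $O^u_r$, and the translations carry it to the other double cones because they fix $\Omega$.
In the split case we enlarge the exceptional set as in Corollary \ref{injective}, and get (2).
In the Poincar\'e covariant case the chains for different $u$ are unitarily equivalent, which gives (3).
The last statement is clear.
\end{proof}

\begin{remark}
The shape of the region plays no role.
Let $B\subset\R^n$ be a non-empty bounded set, and let $M_r$ be generated by the algebras $\cA(O_\rho+(0,\bx))$ for which
the open ball of radius $\rho$ about $\bx$ lies in the $r$-neighborhood of $B$.
This is again a causal chain, and Theorem \ref{criterion} applies, whatever the topology of $B$ may be.
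\end{remark}

\begin{remark}
Let $\Omega$ be a cyclic vector defining a KMS state of a von Neumann algebra $M$, with $0<\beta<\infty$ and
$\Ker P=\C\Omega$. It is then separating for $M$.
So Theorem \ref{criterion},(2) applies to the double cone algebras of a net in such a thermal representation.
It also applies to the time band algebras $M_r=\bigvee_{|t|<r}U_tNU_t^*$ of an arbitrary von Neumann subalgebra $N\neq\C$ of $M$,
which are therefore type III$_1$ factors for almost every $r$.
\end{remark}

\section{Examples}

In this section we construct nets with exceptional radii.
Both constructions let the set of generators depend on the size of the double cone, a device found also in \cite{Lu}.
The letter $g$ will denote an element of the proper orthochronous Poincar\'e group.

\begin{lemma}\label{geometry}
Suppose that $gO_s\subset O_r$. Then $s\leq r$, and
\begin{itemize}
\item[(1)] if $s=r$, then $g$ is a spatial rotation;
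\item[(2)] the time coordinate of $g(0,\bx)$ has modulus at most $2(r-s)$ whenever $|\bx|\leq s$;
\item[(3)] $gO_{s-c/s}\subset O_{r-c/r}$ for $0\leq c<s^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $gx=\Lambda x+w$, and let $u=\Lambda u_0$ have time component $\cosh\theta$, where $\theta\geq0$.
Comparing the tips, we see that the inclusion is equivalent to
\begin{equation}\label{tips}
ru_0-su\pm w\in\overline{V_+}.
\end{equation}
Adding the two relations, we get $r-s\cosh\theta\geq s\sinh\theta$, that is $se^\theta\leq r$.
If $s=r$, then $\theta=0$ and $\pm w\in\overline{V_+}$, which proves (1).
The time component of $w$ has modulus at most $r-s\cosh\theta$.
So the modulus in (2) is at most
$$r-s\cosh\theta+s\sinh\theta=r-se^{-\theta}\leq r-s^2/r\leq2(r-s).$$
Finally, replacing $r$ and $s$ by $r-c/r$ and $s-c/s$ adds the vector $c(u/s-u_0/r)$ to the left-hand side of (\ref{tips}).
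This vector is in $\overline{V_+}$ because $e^{-\theta}/s\geq1/r$.
\end{proof}

\subsection{Type I factors}
Let $n=3$, and let $\cB$ be the net of the massive free scalar field.
It has the Reeh--Schlieder property, and it is split (\cite{Bu}, \cite{BW}).
Thus $\cB(O_\rho)\subset\cB(O_{\rho'})$ is a standard split inclusion for $\rho<\rho'$.
By a theorem of Doplicher and Longo \cite{DL}, such an inclusion has a canonical intermediate type I factor, which is
normalized by every unitary that fixes $\Omega$ and normalizes the two algebras.
In particular this factor is rotation invariant.

\begin{theorem}\label{typeI}
Let $D\subset(1,\infty)$ be a non-empty countable set.
There is a Poincar\'e covariant local net on $\R^{1+3}$ such that $\cA(O)$ is a type I$_\infty$ factor for every double cone
$O$ with radius in $D$.
\end{theorem}

\begin{proof}
Enumerate $D=\{r_1,r_2,\dots\}$, and set
$$c^-(r)=\sum_{r_j\geq r}2^{-j},\qquad c^+(r)=\sum_{r_j>r}2^{-j}.$$
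For $r\in D$ we have $c^+(r)<c^-(r)<r^2$. Let $N_r$ be the canonical type I factor with
$$\cB(O_{r-c^-(r)/r})\subset N_r\subset\cB(O_{r-c^+(r)/r}).$$
It is infinite dimensional, and $\Omega$ is cyclic for it.
We define $\cA(O)$ to be the von Neumann algebra generated by all $U(g)N_sU(g)^*$ with $s\in D$ and $gO_s\subset O$.
Isotony and covariance are clear, and $\cA(O)\subset\cB(O)$. So $\cA$ is a Poincar\'e covariant local net.

Let $r,s\in D$ and $gO_s\subset O_r$.
If $s=r$, then $g$ is a rotation and $U(g)N_sU(g)^*=N_r$.
If $s<r$, then $c^+(s)\geq c^-(r)$, and Lemma \ref{geometry},(3) gives
$$U(g)N_sU(g)^*\subset\cB(O_{r-c^+(s)/r})\subset\cB(O_{r-c^-(r)/r})\subset N_r.$$
Therefore $\cA(O_r)=N_r$.
\end{proof}

If $D$ is dense in $(1,\infty)$, then type I factors and, by Theorem \ref{main}, type III$_1$ factors both occur for dense
sets of radii in $(1,\infty)$.
In this net the algebras of radius at most $1$ are trivial.
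The next example has no such minimal length.

\subsection{Centers on a Cantor set}
We use a generalized free field with mass dependent weights, as in \cite{DR}.
The weights come from a vibrating string (see \cite{DM}) which is very heavy and stiff near a Cantor set.

Fix $1<c<b$, and set $\ell_k=2^{-k}(k+1)^{-b}$.
Let $E_0=[1,2]$. We obtain $E_k$ from $E_{k-1}$ by retaining, in each component, the two closed intervals of length
$\ell_k$ at its ends. Let $E=\bigcap_kE_k$.
Consider the probability measure on $E$ giving mass $2^{-k}$ to each component of $E_k$.
An interval $I$ with $\ell_k\leq|I|<\ell_{k-1}$ meets at most two components of $E_{k-1}$.
So its mass is at most $2^{2-k}$, which is bounded by a constant times $h_b(|I|)$. Hence
\begin{equation}\label{large}
\mathcal{H}^{h_b}(E)>0.
\end{equation}

We define $\varrho$ on $[0,\infty)$ to be $(k+1)^c$ on $E_k\setminus E_{k+1}$, and $1$ elsewhere.
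Since $|E_k|=(k+1)^{-b}$, the function $\varrho$ is locally integrable, and $\varrho\geq(k+1)^c$ almost everywhere on $E_k$.
Let $m=\delta_0+\varrho\,dy$ and $\fh=L^2([0,\infty),m)$. We consider the form
$$q(v)=\frac19\int_0^\infty|v'|^2\varrho\,dy+\int|v|^2\,dm$$
on the locally absolutely continuous functions for which it is finite.
It is closed and densely defined. Let $A\geq1$ be the self-adjoint operator with $\|Av\|^2=q(v)$, and set
$A_p=(A^2+p^2)^{1/2}$ for $p\geq0$.
As $\varrho\geq1$, we have
\begin{equation}\label{sobolev}
\sup|v|\leq C\|Av\|,\qquad|v(y)-v(y')|\leq3|y-y'|^{1/2}\|Av\|,
\end{equation}
with a constant $C$.
So for each $y\geq0$ there is a non-zero real function $d_y\in\fh$ such that $v(y)=\inpr{Av}{d_y}$ on the domain of $A$.

\begin{lemma}\label{string}
Let $y,y'\in E\cup\{0\}$. Then
\begin{itemize}
\item[(1)] $d_y$ is in the domain of $A^{1/2}$. We set $e_y=A^{1/2}d_y$.
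\item[(2)] $\inpr{AA_p^{-1}\sin(tA_p)e_y}{e_{y'}}=0$ for $p\geq0$ and $|t|\leq3|y-y'|$.
\item[(3)] $e_0$ is a cyclic vector for $A$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The number $\gamma(p)=\|AA_p^{-1}d_y\|^2$ is the best constant in the inequality
$$|v(y)|^2\leq\gamma(p)\big(q(v)+p^2\|v\|^2\big).$$
The function $\gamma$ is bounded, and by the spectral theorem it suffices to show that $\int_1^\infty\gamma(p)\,dp<\infty$.
For $y=0$, the atom of $m$ gives $\gamma(p)\leq p^{-2}$.
For $y\in E$, let $I$ be the component of $E_k$ containing $y$. Then
$$|v(y)|^2\leq\frac{2}{\ell_k}\int_I|v|^2+2\ell_k\int_I|v'|^2
\leq\frac{18\ell_k}{(k+1)^c}\big(q(v)+\ell_k^{-2}\|v\|^2\big).$$
Thus $\gamma(p)\leq18\ell_k(k+1)^{-c}$ for $p\geq1/\ell_k$, and
$$\int_1^\infty\gamma(p)\,dp\leq18\sum_{k=0}^\infty\frac{\ell_k}{\ell_{k+1}}(k+1)^{-c}<\infty.$$

(2) We first show that waves travel with speed at most $1/3$.
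Let $v_0\in\fh$ and $v(t)=A_p^{-1}\sin(tA_p)v_0$.
For $\kappa>0$ and a bounded real Lipschitz function $\chi$ with $|\chi'|\leq3$, we set
$$\cE(t)=\int e^{\kappa\chi}\big(|\dot v|^2+(1+p^2)|v|^2\big)\,dm+\frac19\int e^{\kappa\chi}|v'|^2\varrho\,dy.$$
If $v_0$ is in the domain of $A^2$, then testing the equation $\ddot v=-A_p^2v$ against $e^{\kappa\chi}\dot v$ gives
$$|\dot\cE(t)|=\frac{2\kappa}{9}\Big|\RE\int\chi'e^{\kappa\chi}v'\,\overline{\dot v}\,\varrho\,dy\Big|\leq\kappa\cE(t).$$
Hence $\cE(t)\leq e^{\kappa|t|}\int e^{\kappa\chi}|v_0|^2\,dm$, and by density this holds for every $v_0\in\fh$.
Suppose that $v_0$ is supported by a closed set $S$.
Taking $\chi=\min\{3\,\mathrm{dist}(\cdot,S),|t|+1\}$ and letting $\kappa\to\infty$, we see that $v(t)$ is supported
within distance $|t|/3$ of $S$.
The same is then true of $T_tv_0$, where
$$T_t=\int_0^tA_p^{-1}\sin(sA_p)\,ds=A_p^{-2}(1-\cos tA_p).$$

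Let $v_{y,\delta}$ be the characteristic function of $[y,y+\delta]$ divided by its $m$-measure.
By (\ref{sobolev}), $A^{-1}v_{y,\delta}$ converges to $d_y$ as $\delta\to0$.
Since $A^2T_t$ is bounded, for $|t|<3|y-y'|$ we get
$$\inpr{AT_te_y}{e_{y'}}=\inpr{A^2T_td_y}{d_{y'}}=\lim_{\delta\to0}\inpr{T_tv_{y,\delta}}{v_{y',\delta}}=0.$$
Differentiating in $t$, we obtain (2) for these $t$.
The end points follow by continuity, and the case $t=0$ is trivial.

(3) The vectors $e_0$ and $d_0$ generate the same cyclic subspace.
Let $v$ be orthogonal to this subspace and have bounded spectral support. It suffices to show that $v=0$.
The functions $v_k=(A^2-1)^kv$ satisfy $v_k(0)=\inpr{Av_k}{d_0}=0$, and $\sup|v_k|$ grows at most exponentially by
(\ref{sobolev}).
For every $\varphi$ in the domain of $A$ we have
$$\frac19\int v_k'\,\overline{\varphi'}\,\varrho\,dy=\inpr{v_{k+1}}{\varphi}.$$
Fix $y>0$ and take $\varphi(z)=\int_{\min\{z,y\}}^y\varrho^{-1}$, so that $0\leq\varphi\leq y$.
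This gives $|v_k(y)|\leq9y\int_0^y|v_{k+1}|\varrho$. By iteration,
$$|v(y)|\leq\frac{1}{k!}\Big(9y\int_0^y\varrho\Big)^k\sup|v_k|,$$
which tends to $0$ as $k\to\infty$.
\end{proof}

By (3), we may identify $\fh$ with $L^2([1,\infty),\sigma)$ for a finite measure $\sigma$, in such a way that $A$ is the
multiplication by the variable $a$ and $e_0=1$.
Since $A$ commutes with complex conjugation, each $e_y$ becomes a real function $e_y(a)$.
For $\bp\in\R^n$ and $a\geq1$, we write $k=(k_0,\bp)$ with $k_0=(a^2+|\bp|^2)^{1/2}$.
The measure
$$d\Sigma(k)=\frac{a}{k_0}\,d\bp\,d\sigma(a)$$
on $V_+$ is Lorentz invariant.
The Poincar\'e group acts on $L^2(\Sigma)$ by $(V(g)\psi)(k)=e^{ik\cdot w}\psi(\Lambda^{-1}k)$, where $gx=\Lambda x+w$.
For a compactly supported finite real measure $f$ on $\R^{1+n}$ and $y\in E\cup\{0\}$, we set
$$[f,y](k)=e_y(a)\int e^{ik\cdot x}\,df(x).$$
If $[f,y]\in L^2(\Sigma)$, then $V(g)[f,y]=[gf,y]$, where $gf$ is the image measure.
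Square integrability holds when $f$ is a smooth function.
It also holds for the sharp time measure
$$f_*=\delta_0(dt)\otimes f_0(\bx)\,d\bx,$$
where $f_0\neq0$ is a fixed smooth real function with compact support in the open unit ball, because $a/k_0\leq1$ and
$e_y\in L^2(\sigma)$.

For a double cone $O$, let $K_O$ be the closed real span of the vectors
\begin{align*}
&[f,0]\quad\mbox{with}\ f\in C_c^\infty(O,\R),\\
&[gf_*,s]\quad\mbox{with}\ s\in E\ \mbox{and}\ gO_s\subset O.
\end{align*}
On the symmetric Fock space over $L^2(\Sigma)$, with Weyl operators $W(\xi)$ and vacuum $\Omega$, we set
$$\cA(O)=\{W(\xi);\;\xi\in K_O\}''.$$

\begin{theorem}\label{center}
The net $\cA$ is a Poincar\'e covariant local net with the Reeh--Schlieder property, and $\cA(O_r)$ has a non-trivial
center for every $r\in E$.
In consequence, for every $n\geq1$ and $b>1$, the exceptional set in Theorem \ref{main} can have positive
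$\mathcal{H}^{h_b}$-measure, whereas its $\mathcal{H}^{h_1}$-measure is always zero.
\end{theorem}

\begin{proof}
Isotony and covariance under the second quantization of $V$ are built into the definition.
The spectrum condition and the uniqueness of the vacuum hold because $\Sigma$ is carried by the masses $a\geq1$.

Let $f$ and $\tilde f$ be smooth, with spacelike separated supports.
Up to a constant, $\IM\inpr{[f,y]}{[\tilde f,y']}$ is the integral, against the real measure
$a\,e_y(a)e_{y'}(a)\,d\sigma(a)$, of the commutator of the free field of mass $a$ smeared with $f$ and $\tilde f$.
So it vanishes.
The measure $gf_*$ is compactly supported in $gO_s$, as $s\geq1$.
Mollifying it, we see that $[gf_*,s]$ is a norm limit of vectors $[f,s]$ with $f\in C_c^\infty(gO_s,\R)$.
This proves locality.

Suppose that $\psi\in L^2(\Sigma)$ is orthogonal to $K_O$, and let $f\in C_c^\infty(O,\R)$.
The Fourier transform of the finite measure $[f,0]\,\overline{\psi}\,d\Sigma$ vanishes near the origin, and this measure
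is carried by $V_+$. As in Lemma \ref{separating}, it must be zero.
Since $e_0=1$ and $f$ is arbitrary, we get $\psi=0$.
Hence $K_O+iK_O$ is dense, and so $\Omega$ is cyclic for $\cA(O)$ (\cite{Ara1}).

Now let $r\in E$, and consider the non-zero vector $\xi_r=[f_*,r]\in K_{O_r}$.
We claim that $\xi_r\in K_{O_r}'$.
Let $[f,y]$ be one of the generators of $K_{O_r}$, and let $\hat f_0(\bp)=\int e^{-i\bp\cdot\bx}f_0(\bx)\,d\bx$.
Since $\hat f_0$ is integrable, Fubini's theorem gives
$$\inpr{[f,y]}{\xi_r}=\int df(t,\bx)\int d\bp\;e^{-i\bp\cdot\bx}\,\overline{\hat f_0(\bp)}\,
\inpr{AA_{|\bp|}^{-1}e^{itA_{|\bp|}}e_y}{e_r}.$$
We write $e^{itA_{|\bp|}}=\cos(tA_{|\bp|})+i\sin(tA_{|\bp|})$.
The substitution $\bp\to-\bp$ shows that the integrals containing the cosine and the sine are both real.
So by Lemma \ref{string},(2), the imaginary part vanishes provided $|t|\leq3|r-y|$ on the support of $f$.
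For generators of the first kind, $y=0$ and $|t|<r$.
For those of the second kind, $y=s$ and $|t|\leq2(r-s)$ by Lemma \ref{geometry},(2).
This proves the claim.

Therefore $W(\xi_r)$ belongs to $\cA(O_r)$ and commutes with it.
It is not a scalar, as $\inpr{W(\xi_r)\Omega}{\Omega}=e^{-\|\xi_r\|^2/2}<1$.
The last statement follows from (\ref{large}) and Theorem \ref{main}.
\end{proof}

Both of our examples acquire new generators at the exceptional radii.
Call a net additive if, for every $\ve>0$, each $\cA(O)$ is generated by the algebras of the double cones of radius less
than $\ve$ contained in $O$.
Theorem \ref{main} applies to such nets, but it leaves the following question open.

\begin{problem}
Can a Poincar\'e covariant additive local net have an exceptional radius?
\end{problem}

\end{document}
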